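\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Baut}{Baut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}

\begin{document}

\title[Realizing homotopy types as classifying spaces]
{Every connected homotopy type classifies the fibrations with some simply-connected fibre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A long-standing question in rational homotopy theory asks whether every simply-connected rational
homotopy type is a classifying space $\Baut_1(X)$. We show that it is, and that the statement holds
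integrally and with fundamental group: every connected $CW$-complex is weakly equivalent to
$\Baut(X)$ for some simply-connected $X$. The proof rests on the description of the fibre of a
collapse map as a half-smash with a loop space.
\end{abstract}

\maketitle

\section{Introduction}

For a $CW$-complex $X$, let $\aut(X)$ be the monoid of self-equivalences of $X$ and let $\aut_1(X)$
be the component of the identity. The space $\Baut(X)$ classifies fibrations with fibre $X$~\cite{May}.
Its fundamental group is the group $\mathcal{E}(X)$ of homotopy classes of self-equivalences and its
universal cover is $\Baut_1(X)$. There are two well known realization problems for these objects
when $X$ is simply-connected.

The first, usually attributed to Schlessinger, is one of the open problems in~\cite[Section 39]{FHT}.
It asks whether every simply-connected rational homotopy type occurs as $\Baut_1(X)$. Much of the
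evidence has been negative. Gatsinzi~\cite{Ga} showed that $\Baut_1(X)$ has infinite rational category
for certain classes of spaces $X$. Lupton and Smith~\cite{LS1,LS2} realized an infinite family of
finite complexes, but proved that $\mathbb{C}P^2$ and $S^4$, among others, cannot be realized by
an $X$ with finite-dimensional rational homotopy.

The second is Kahn's problem~\cite{Ka} of which groups occur as $\mathcal{E}(X)$. Costoya and
Viruel~\cite{CV} realized all finite groups using rational spaces, and Benkhalifa~\cite{Be} treated
arbitrary groups using $p$-local spaces. These results do not prescribe the higher homotopy groups
of $\aut(X)$.

In this paper we realize the whole homotopy type of $\Baut(X)$ at once. No localization is needed,
but any localization is allowed.

\begin{theorem}\label{main}
Let $R$ be a subring of $\Q$ and let $N\geq 1$. Let $B$ be a connected $CW$-complex such that
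$\pi_n(B)$ is an $R$-module for all $n\geq 2$. Then there is an $N$-connected $R$-local
$CW$-complex $X$ such that:
\begin{enumerate}
\item[(a)] $\Baut_1(X)$ is weakly equivalent to the universal cover of $B$;
\item[(b)] $\Baut(X)$ is weakly equivalent to $B$;
\item[(c)] if $\pi_1(B)$ is finite and $\pi_n(B)$ is finitely generated over $R$ for all $n\geq 2$,
then each $H_n(X;R)$ is finitely generated over $R$.
\end{enumerate}
\end{theorem}

Taking $R=\Q$ answers the first problem affirmatively, with $X$ of finite type when $B$ is.
For $R=\Z$ the hypothesis on $B$ is empty. As far as we know, part~(a) is new even for $R=\Q$ and
$B=\mathbb{C}P^2_{\Q}$. Our spaces $X$ have infinitely many nonzero rational homotopy groups,
which by~\cite{LS1} cannot be avoided in general.

Taking $B=K(\pi,1)$ gives a strong answer to the second problem. Every group $\pi$ is $\mathcal{E}(X)$
for a simply-connected $X$ such that all components of $\aut(X)$ are weakly contractible. If $\pi$ is
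finite then $X$ may be chosen to have finitely many cells in each dimension.

Our starting point is the method by which Huang and Theriault~\cite{HT} decompose loop spaces of
Poincar\'e Duality complexes. They collapse a subcomplex $\Sigma A$ to reach a simpler complex $V$,
and use a theorem of Beben and Theriault~\cite{BT} to identify the fibre of the collapse map with
$(\Sigma\Omega V\wedge A)\vee\Sigma A$, which is the half-smash
$\Sigma A\rtimes\Omega V=\Sigma A\wedge(\Omega V)_+$. We apply the same method to a collapse onto an
infinite product of spheres $C$, and keep track of the holonomy. The group $\Omega C$ acts freely on
the half-smash away from the basepoint, and we show that this leaves it only one homotopy fixed
point. The relative form of this statement is as follows.

\begin{theorem}\label{lift}
Let $C=\prod_{i\geq 1}S^{d_i}$ be a product of $R$-local spheres of distinct dimensions $d_i\geq 3$.
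Given a map $U\to W$, form the homotopy pushout
\[W^+=W\cup_U(U\times C)\]
and let $q\colon W^+\to C$ collapse $W$ and project $U\times C$ to $C$. Suppose that $U$ and $W^+$ are
connected, nilpotent and $R$-local, and that $\pi_1(U)\to\pi_1(W^+)$ is onto. If $f\colon C\to W^+$ is a
map such that $q\circ f$ is a homotopy equivalence, then the space of lifts of $f$ to $U\times C$ is
weakly contractible.
\end{theorem}

Gluing in $U\times C$ therefore marks $U$ in a way that self-maps have to respect. To prove
Theorem~\ref{main} we mark the orbits of an action of $\Omega B$, then the orbits of the enlarged
space, and so on. The general plan of encoding a combinatorial object in a space in order to control
its symmetries is familiar from~\cite{CV}.

\section{Preliminary results}

We work in the $\infty$-categories of spaces and spectra~\cite{L1,L2}. Thus limits, colimits and
fibres are homotopy invariant, equivalences are weak equivalences, and a group is a loop space.
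A \emph{family} $M$ of spaces or spectra over a space $C$ is a functor $c\mapsto M_c$ on $C$. Its limit
$\Gamma(C;M)$ is the space or spectrum of sections. Families of spaces correspond to maps into $C$,
and the inclusion of the basepoint corresponds to the family $\Omega_cC$ of paths from the basepoint
to $c$.

Fix $R$. A space is \emph{local} if it is connected, nilpotent and $R$-local. If the fibre of a map of
local spaces is connected then it is local~\cite[Chapter II]{HMR}. Spheres are localized at $R$, and an
infinite product of spheres means the union of its finite subproducts. We need two results from the
literature. The first collects standard facts from Goodwillie calculus; see~\cite{G2,G3,Jo} and
\cite[Section 6.1]{L2}.

\begin{theorem}\label{calculus}
\begin{enumerate}
\item[(a)] There is a tower of functors $P_j$ on pointed spaces, with $P_0=*$, such that
$Z\simeq\lim_jP_jZ$ naturally for simply-connected $Z$. The fibre of $P_jZ\to P_{j-1}Z$ is naturally
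$\Omega^\infty D_j(\Sigma^\infty Z)$. Here $D_j(M)=(\partial_j\wedge M^{\wedge j})_{h\Sigma_j}$ is
$j$-excisive and $\partial_j$ is a finite spectrum with a $\Sigma_j$-action.
\item[(b)] Let $F$ be a reduced $j$-excisive functor from bounded below $R$-local spectra to $R$-local
spectra. Its cross effect $\mathrm{cr}_jF(M_1,\ldots,M_j)$ is a natural retract of
$F(M_1\vee\cdots\vee M_j)$, and is symmetric and exact in each variable. If it vanishes then $F$ is
$(j-1)$-excisive. If $L$ is exact in each of $j$ variables then $M\mapsto L(M,\ldots,M)$ is
$j$-excisive.\hfill$\Box$
\end{enumerate}
\end{theorem}

The second is due to Hopkins~\cite{Ho}; see also~\cite{E}. For any connected $Z$ he identifies the limit
below with the Bousfield-Kan $\Z$-completion.

\begin{theorem}\label{hopkins}
If $Z$ is connected and nilpotent then the natural map $Z\to\lim_F Z*F$ is an equivalence, where $F$ runs
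over the poset of nonempty finite subsets of $\N$ and $*$ is the join.\hfill$\Box$
\end{theorem}

A \emph{thickening} of a space, or of a diagram of spaces, is a map $i\colon U\to U'$ together with a
retraction $r\colon U'\to U$. A pushout of a thickening is a thickening. Given thickenings of $U$ and
$W$, the \emph{compression} of a map $f\colon U'\to W'$ is $r\circ f\circ i\colon U\to W$.

\begin{lemma}\label{limit}
Let $U^0\to U^1\to\cdots$ and $W^0\to W^1\to\cdots$ be sequences of thickenings of connected spaces,
with colimits $U$ and $W$. If the connectivity of $W^{n-1}\to W^n$ tends to infinity then compression
gives an equivalence $\Map(U,W)\simeq\lim_n\Map(U^n,W^n)$.
\end{lemma}

\begin{proof}
The retractions assemble to maps $W\to W^n$ whose connectivity tends to infinity, so
$W\simeq\lim_nW^n$. Hence $\Map(U,W)\simeq\lim_{m,n}\Map(U^m,W^n)$, and this limit may be computed along
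the diagonal.
\end{proof}

A \emph{colouring} of a poset $P$ is a function $P\to\N$ whose fibres, the colour classes, are
antichains. A \emph{covering} is a map of posets $\widetilde P\to P$ which, for each
$\alpha\in\widetilde P$ with image $\sigma$, restricts to isomorphisms
$\widetilde P_{\leq\alpha}\cong P_{\leq\sigma}$ and $\widetilde P_{\geq\alpha}\cong P_{\geq\sigma}$. It
inherits a colouring from $P$.

\begin{lemma}\label{poset}
Every space $E$ is equivalent to the realization of a coloured poset $P$ such that any colour
preserving automorphism of a covering of $P$ lies over the identity of $P$. If $E$ is equivalent to a
countable complex then the colouring may be taken to be injective.
\end{lemma}

\begin{proof}
Let $Q$ be the face poset of a simplicial complex equivalent to $E$. In the countable case take $P=Q$
with any injective colouring.

In general we use the standard trees of decreasing sequences of ordinals. Choose distinct ordinals
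$\rho(\sigma)$ for $\sigma\in Q$. Let $P$ consist of the tuples $(\sigma;\rho_1,\ldots,\rho_l)$ with
$l\geq 0$ and $\rho(\sigma)=\rho_0>\rho_1>\cdots>\rho_l$. Its order is generated by the order of $Q$ on
the tuples with $l=0$ and by placing each tuple below its initial segments. Forgetting the ordinals is a
retraction $r\colon P\to Q$ with $\mathrm{id}\leq r$, so $|P|\simeq E$. Give a tuple the colour
$2\dim\sigma$ if $l=0$ and $2l-1$ otherwise.

In a covering, call $\beta$ a child of $\alpha$ if $\beta$ has odd colour and lies immediately below
$\alpha$. Each element of odd colour has one parent. The child relation is well founded, and an element
over $(\sigma;\rho_1,\ldots,\rho_l)$ has rank $\rho_l$. So the image of an element in $P$ is determined by
its rank and the ranks of its ancestors. These are preserved by a colour preserving automorphism.
\end{proof}

\section{The case of a single product of spheres}

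In this section we prove Theorem~\ref{lift}. Let $C$ be as in that theorem and let $C_{\leq m}$ be the
product of its first $m$ factors. For a family $M$ of $R$-local spectra over $C$ we have
$\Gamma(C;M)\simeq\lim_m\Gamma(C_{\leq m};M)$. The spectrum $\Gamma(C_{\leq m};M)$ is unchanged if the
spheres are replaced by unlocalized ones. It is therefore a finite limit, and commutes with exact
functors. Call $M$ \emph{negligible} if it is bounded below and all the restrictions
$\Gamma(C_{\leq m+1};M)\to\Gamma(C_{\leq m};M)$ are null homotopic.

The first lemma is an analogue of the vanishing of $H^*(\pi;\Z\pi)$ for a free abelian group $\pi$ of
infinite rank.

\begin{lemma}\label{wang}
If $A$ is a bounded below $R$-local spectrum then the family $M_c=A\wedge(\Omega_cC)_+$ is negligible.
\end{lemma}

\begin{proof}
Put $d=d_{m+1}$. Over $C_{\leq m}\times S^d$ we have $M_{(c,s)}\simeq M'_c\wedge(\Omega_sS^d)_+$ for a
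family $M'$ over $C_{\leq m}$. Let $A'=\Gamma(C_{\leq m};M')$. Taking sections over $C_{\leq m}$ first
identifies the restriction with the left map in the Wang fibration sequence
\[\Gamma\big(S^d;A'\wedge(\Omega_sS^d)_+\big)\longrightarrow A'\wedge(\Omega S^d)_+
\stackrel{x}{\longrightarrow}\Sigma^{1-d}A'\wedge(\Omega S^d)_+.\]
Here $x$ is multiplication by the bottom sphere of $\Omega S^d$. By James~\cite{Ja}, the $R$-localization
of $\Sigma^\infty(\Omega S^d)_+$ is the free associative algebra $\bigvee_{a\geq 0}S^{a(d-1)}$ on that
sphere. So $x$ is the inclusion of the summands with $a\geq 1$. It has a left inverse, and therefore the
left map is null homotopic.
\end{proof}

We next pass to the functors $D_j$. Some care is needed, since $\Gamma(C;-)$ does not commute with
homotopy orbits. We replace them by homotopy fixed points, as in McCarthy's dual calculus~\cite{Mc}. Call
a functor $F$ on bounded below $R$-local spectra \emph{convergent} if $F(M)\simeq\lim_tF(M_t)$ whenever
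$M$ maps to a tower $\{M_t\}$ by maps whose connectivity tends to infinity. Limits of convergent functors
are convergent. Each $D_j$ is convergent, because the connectivity of $D_j(M)\to D_j(M_t)$ also tends to
infinity.

\begin{lemma}\label{poly}
Let $F$ be as in Theorem~\ref{calculus}~(b) and convergent. If $M$ is negligible then
$\Gamma(C;F(M))\simeq 0$.
\end{lemma}

\begin{proof}
Induct on $j$, the case $j=0$ being trivial. Let $L=\mathrm{cr}_jF$. If $A_2,\ldots,A_j$ are constant
families then exactness gives
\[\Gamma(C_{\leq m};L(M,A_2,\ldots,A_j))\simeq L(\Gamma(C_{\leq m};M),A_2,\ldots,A_j).\]
The maps in this tower are null homotopic, so $\Gamma(C;L(M,A_2,\ldots,A_j))\simeq 0$. As $C$ is
simply-connected, each Postnikov section $\tau_{\leq t}M$ is a finite extension of constant families.
Hence $\Gamma(C;L(M,\tau_{\leq t}M,\ldots,\tau_{\leq t}M))\simeq 0$. Since $F$ is convergent and $L$ is a
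retract of $F$ applied to a wedge, passing to the limit in $t$ gives $\Gamma(C;L(M,\ldots,M))\simeq 0$.

Define $F'(A)=L(A,\ldots,A)^{h\Sigma_j}$. This functor is reduced, $j$-excisive and convergent, and
$\Gamma(C;F'(M))\simeq 0$ because limits commute. The diagonal $A\to A^{\vee j}$ induces a natural map
$F\to F'$. The $j^{th}$ cross effect of $A\mapsto L(A,\ldots,A)$ is a sum of copies of $L$ permuted freely
and transitively by $\Sigma_j$. So $\mathrm{cr}_jF'\simeq L$, and $F\to F'$ induces the identity of $L$.
Its fibre $F''$ is therefore $(j-1)$-excisive, as well as reduced and convergent. By induction
$\Gamma(C;F''(M))\simeq 0$, and the lemma follows.
\end{proof}

For an unpointed space $Z$ write $SZ$ for the cofibre of $Z\to *$.

\begin{proposition}\label{sections}
Let $Z$ be a family of local spaces over $C$. Suppose that there is a pointed space $D$ and an
equivalence of pointed families $SZ_c\simeq D\rtimes\Omega_cC$. Then $\Gamma(C;Z)$ is contractible.
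\end{proposition}

\begin{proof}
By Theorem~\ref{hopkins} it suffices to show that $\Gamma(C;Z*F)$ is contractible for each nonempty finite
set $F$. Collapsing one cone identifies $Z*F$ with the fibrewise wedge $Z'$ of $|F|-1$ copies of $SZ$. This
is a pointed family of simply-connected local spaces. Its suspension spectrum is $R$-local, so has the form
$A\wedge(\Omega_cC)_+$ with $A$ connective and $R$-local. It is negligible by Lemma~\ref{wang}.
Lemma~\ref{poly} gives $\Gamma(C;D_j(\Sigma^\infty Z'))\simeq 0$ for all $j$. By
Theorem~\ref{calculus}~(a) and induction, each $\Gamma(C;P_jZ')$ is contractible, and hence so is their
limit $\Gamma(C;Z')$.
\end{proof}

It remains to find the half-smash.

\begin{proof}[Proof of Theorem~\ref{lift}]
Let $U_c$, $W_c$ and $Z_c$ be the fibres over $f(c)$ of the maps from $U$, $W$ and $U\times C$ to $W^+$. The
space of lifts is $\Gamma(C;Z)$, and the hypotheses imply that each $Z_c$ is local. By Mather's Cube
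Theorem~\cite{Mat}, taking fibres in the pushout defining $W^+$ gives a pushout of families
$W_c\cup_{U_c}Z_c\simeq *$. Therefore $SZ_c$ is the cofibre of $U_c\to W_c$.

Let $D_U\to D_W\to C$ be the total spaces of these two families. The composite of $D_W\to C$ with $q\circ f$
factors through the restriction of $q$ to $W$, which is constant. Since $q\circ f$ is an equivalence,
$D_W\to C$ is null homotopic. A null homotopy identifies the map of families $U_c\to W_c$ with
$D_U\times\Omega_cC\to D_W\times\Omega_cC$. Thus
\[SZ_c\simeq(D_W/D_U)\rtimes\Omega_cC\]
and Proposition~\ref{sections} applies.
\end{proof}

\begin{remark}
If $U=*$ and $W=\Sigma A$ then $q$ is the collapse map in the fibration
$\Sigma A\rtimes\Omega C\to\Sigma A\vee C\to C$ given by~\cite[Theorem 2.1]{HT}. Theorem~\ref{lift} then says
that this fibration has a contractible space of sections.
\end{remark}

\section{The case of a group with finitely many nonzero homotopy groups}\label{sec:step}

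Let $K$ be a group whose identity component $K_0$ is local, and suppose that $\pi_a(K)=0$ for $a\geq b$,
where $b\geq 1$. Let $U$ be a $b$-connected local space with an action of $K$, and let $\iota\colon U\to X$
be a map to a simply-connected local space. We construct an equivariant thickening $U'$ of $U$ such that
only those deformations of $\iota$ which come from $K$ survive to $U'$.

Choose a coloured poset $P$ for the homotopy orbit space $U_{hK}$ as in Lemma~\ref{poset}, with an injective
colouring in the countable case. Let $T_\sigma$ be the fibre of $U\to U_{hK}$ over $\sigma\in P$. Then $T$
is a diagram of spaces with a $K$-action, each equivalent to $K$. All its maps are equivalences and its
colimit is $U$.

List the colour classes as $P_1,P_2,\ldots$ with each one repeated infinitely often. Choose distinct
integers $d(n,i)\geq 3$ for $n,i\geq 1$ and put $C_n=\prod_iS^{d(n,i)}$. Define diagrams $Y^n$ of
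$CW$-complexes and inclusions, indexed by $P$, as follows. Let $Y^0_\tau=*$. Obtain $Y^n_\tau$ from
$Y^{n-1}_\tau$ by attaching a copy of $Y^{n-1}_\sigma\times C_n$ along $Y^{n-1}_\sigma$ for each
$\sigma\in P_n$ with $\sigma\leq\tau$. The projections make $Y^n$ a thickening of $Y^{n-1}$. As $P_n$ is an
antichain, $Y^n_\sigma=Y^{n-1}_\sigma\times C_n$ for $\sigma\in P_n$. Define
\[U^n=\colim_{\sigma\in P}\,(T_\sigma\times Y^n_\sigma),\qquad X^n=X\cup_UU^n,\]
with $K$ acting on $U^n$ through $T$. Let $Y$, $U'$ and $X'=X\cup_UU'$ be the colimits over $n$, and let
$\iota'\colon U'\to X'$ be the induced map.

It is convenient to separate the components of the orbits. Let $\widetilde P$ be the poset of pairs
$\alpha=(\sigma,T_\alpha)$, where $T_\alpha$ is a component of $T_\sigma$. This is a covering of $P$ with
realization $U_{hK_0}$. It is connected and $\pi_0(K)$ acts freely and transitively on its fibres, so its
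group of automorphisms over $P$ is $\pi_0(K)$. Let $\widetilde P_n$ be the preimage of $P_n$ and put
\[V^n_\alpha=T_\alpha\times Y^n_\sigma,\qquad V_\alpha=T_\alpha\times Y_\sigma.\]
Then $U'\simeq\colim_{\widetilde P}V$. The diagram $V^n$ is obtained from $V^{n-1}$ by attaching, for each
$\alpha\in\widetilde P_n$, a pair of diagrams that is constant on $\widetilde P_{\geq\alpha}$ and empty
elsewhere. As $\widetilde P_{\geq\alpha}$ is contractible, taking colimits gives
\begin{equation}\label{attach}
X^n\simeq X^{n-1}\cup_{\coprod V^{n-1}_\alpha}\coprod_{\alpha\in\widetilde P_n}(V^{n-1}_\alpha\times C_n),
\end{equation}
and likewise for $U^n$. So only cells of dimension at least $\min_id(n,i)$ are attached at stage $n$, and
this number tends to infinity. The spaces $Y^n_\sigma$, $U^n$ and $X^n$, and their colimits, are
simply-connected with $R$-local reduced homology, and hence are local.

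A \emph{marker} is a pair $(\alpha,n)$ with $\alpha\in\widetilde P_n$. It determines homotopy classes
\[j_{\alpha,n}\colon C_n\to V^{n-1}_\alpha\times C_n\to U',\qquad q_{\alpha,n}\colon X'\to X^n\to C_n,\]
where the last map projects the piece of~(\ref{attach}) indexed by $\alpha$ and collapses the rest. Call
$f\colon U'\to X'$ \emph{marked} if $q_{\alpha,n}\circ f\circ j_{\alpha,n}$ is an equivalence for every
marker. The marked maps form a union of components of $\Map(U',X')$ that contains $\iota'$.

\begin{lemma}\label{natural}
The map $\Theta\colon\Nat_{\widetilde P}(V,V)\to\Map(U',X')$, which takes the colimit of a natural
transformation and composes it with $\iota'$, has contractible fibre over every marked map.
\end{lemma}

\begin{proof}
Fix $\alpha\leq\beta$ in $\widetilde P$. Let $W$ be either $V_\beta$ or $X'$, with its filtration $W^n$. In
both cases $q_{\alpha,n}$ gives a map $W\to C_n$. Suppose that $g\colon V_\alpha\to W$ is such that
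$q_{\alpha,n}\circ g$ restricts to an equivalence on $C_n$ for all $n$ with $\alpha\in\widetilde P_n$. We
claim that the space of lifts of $g$ through $V_\alpha\to W$ is contractible.

By Lemma~\ref{limit} this space is the limit of the spaces of lifts of the compressions
$g^n\colon V^n_\alpha\to W^n$ through $V^n_\alpha\to W^n$. It suffices to consider the infinitely many $n$
with $\alpha\in\widetilde P_n$. For these $V^n_\alpha=V^{n-1}_\alpha\times C_n$. Attaching this piece after
the others exhibits $W^n$ as a space $W^+$ as in Theorem~\ref{lift}, with collapse map $q_{\alpha,n}$. The
condition on fundamental groups holds because $T_\alpha\simeq T_\beta$ and $X^n$ is simply-connected. Since
$V^{n-1}_\alpha$ is connected, the theorem applies to the restriction of $g^n$ to each $\{u\}\times C_n$.
The space of lifts of $g^n$ is the limit over $u\in V^{n-1}_\alpha$ of the resulting contractible spaces.
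This proves the claim.

Now let $f$ be marked and let $\Lambda_{\alpha\beta}$ be the space of lifts of $f|_{V_\alpha}$ through
$V_\beta\to X'$. The claim for $W=X'$ shows that $\Lambda_{\alpha\alpha}$ is contractible. The claim for
$W=V_\beta$ applies to each point of $\Lambda_{\alpha\beta}$, and shows that all fibres of
$\Lambda_{\alpha\alpha}\to\Lambda_{\alpha\beta}$ are contractible. Hence $\Lambda_{\alpha\beta}$ is
contractible. The end formula for natural transformations expresses $\Theta$ as the map
\[\lim_{\alpha\leq\beta}\Map(V_\alpha,V_\beta)\longrightarrow\lim_{\alpha\leq\beta}\Map(V_\alpha,X')\]
of limits over the twisted arrow category of $\widetilde P$. Its fibre over $f$ is
$\lim\Lambda_{\alpha\beta}$, which is contractible.
\end{proof}

Write $\Map(U,X)_0$ and $\Map(U',X')_0$ for the components of $\iota$ and $\iota'$. The actions on $U$ and
$U'$ give maps from $K_0$ to each of them.

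\begin{proposition}\label{step}
\begin{enumerate}
\item[(a)] The compression of a marked map is homotopic to $\iota$.
\item[(b)] There is a pointed map $\phi$ such that, in the sequence
\[K_0\longrightarrow\Map(U',X')_0\stackrel{\phi}{\longrightarrow}K_0\longrightarrow\Map(U,X)_0,\]
the first two maps compose to the identity and the last two compose to compression, up to pointed homotopy.
\end{enumerate}
\end{proposition}

\begin{proof}
The diagram $V^0$ consists of the spaces $T_\alpha$ and equivalences between them. So
$\Nat_{\widetilde P}(V^0,V^0)$ is the space of self-maps of $U$ over $U_{hK_0}$. This is the space of
sections of the projection $U\times_{U_{hK_0}}U\simeq K_0\times U\to U$, which is $\Map(U,K_0)$. Under this
identification the action of $K_0$ corresponds to the constant maps. Since $U$ is $b$-connected and
$\pi_a(K)=0$ for $a\geq b$, the action is an equivalence $K_0\simeq\Nat_{\widetilde P}(V^0,V^0)$.

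Compression gives the vertical maps in a commutative square of spaces under $K_0$
\[\begin{array}{ccc}
\Nat_{\widetilde P}(V,V)&\stackrel{\Theta}{\longrightarrow}&\Map(U',X')\\
\downarrow&&\downarrow\\
K_0\simeq\Nat_{\widetilde P}(V^0,V^0)&\longrightarrow&\Map(U,X).
\end{array}\]
By Lemma~\ref{natural}, $\Theta$ can be inverted over the marked maps. Let $\phi$ be this inverse followed by
the left vertical map. This proves~(b), and~(a) follows because $K_0$ is connected.
\end{proof}

Finally, we record the effect on homology. A \emph{vertex} is a triple $v=(\alpha,n,i)$ where $(\alpha,n)$ is
a marker and $i\geq 1$. Its dimension is $d(v)=d(n,i)$. A nonempty finite set $S$ of vertices is a
\emph{clique} if, for any two members $(\alpha,n,i)$ and $(\beta,n',i')$, the inequality $n\leq n'$ implies
$\alpha\leq\beta$. Let $\alpha=(\sigma,T_\alpha)$ be the largest element occurring in $S$ and put
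$T_S=T_\alpha$. By construction $\prod_{v\in S}S^{d(v)}$ is a subcomplex of $Y_\sigma$, so there is a map
\begin{equation}\label{clique}
T_S\times\prod_{v\in S}S^{d(v)}\longrightarrow X'.
\end{equation}
For $u\in H_*(T_S;R)$ let $u\,s_S\in H_*(X';R)$ be the image of the product of $u$ with the fundamental
class. These maps are compatible with passing to a subclique $S'$, using the equivalence $T_{S'}\to T_S$.

\begin{lemma}\label{homology}
The classes $u\,s_S$ give an isomorphism $\bigoplus_SH_*(T_S;R)\,s_S\cong H_*(X',X;R)$, where $S$ runs over
all cliques.
\end{lemma}

\begin{proof}
All the inclusions involved have retractions. By induction on $n$, for $\alpha$ over $\sigma$, the module
$\widetilde H_*(Y^n_\sigma;R)$ is free on the cliques whose vertices $(\beta,n',i)$ satisfy
$\beta\leq\alpha$ and $n'\leq n$. By~(\ref{attach}),
\[H_*(X^n,X^{n-1};R)\cong\bigoplus_{\alpha\in\widetilde P_n}
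H_*(T_\alpha;R)\otimes H_*(Y^{n-1}_\sigma;R)\otimes\widetilde H_*(C_n;R).\]
This is the part of the asserted sum in which the largest value of $n'$ is $n$.
\end{proof}

\section{The general case for the identity component}

Let $B$ be as in Theorem~\ref{main} and let $G=\Omega B$. Proposition~\ref{step} requires $U$ to be highly
connected in comparison with the group, so it cannot be applied to $G$ itself. We use a different space for
each Postnikov section of $G$ and join these spaces in a row.

Let $J$ be the category
\[1\longleftarrow 2\longrightarrow 3\longleftarrow 4\longrightarrow 5\longleftarrow\cdots\]
and put $K_{2i-1}=K_{2i}=\Omega(\tau_{\leq i}B)$. An arrow $p\to p'$ gives a homomorphism $K_{p'}\to K_p$
under $G$. Choose a sequence $p(1),p(2),\ldots$ containing each object of $J$ infinitely often. Choose
integers $d(k,n,i)\geq N+p(k)+2$, for $k,n,i\geq 1$, which are all distinct.

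We define diagrams $U^k$ on $J$ such that $U^k_p$ is a $p$-connected local space with an action of $K_p$, and
the map for $p\to p'$ is $K_{p'}$-equivariant. Then $G$ acts on $X^k=\colim_JU^k$. From now on superscripts
refer to this sequence.

Let $U^0_p=*$, so that $X^0\simeq *$. In \emph{round} $k$, put $p=p(k)$ and apply Section~\ref{sec:step} to
the group $K_p$ and the map $U^{k-1}_p\to X^{k-1}$, using the dimensions $d(k,n,i)$. Let $U^k_p$ be the
resulting thickening. For each arrow $p\to p'$ with $p'\neq p$ let
\[U^k_{p'}=U^{k-1}_{p'}\cup_{U^{k-1}_p}U^k_p,\]
and leave the other spaces unchanged. Since $p'\leq p+1$, the connectivity conditions persist. The diagram
$U^k$ is an equivariant thickening of $U^{k-1}$, and
\[X^k\simeq X^{k-1}\cup_{U^{k-1}_p}U^k_p\]
is the space called $X'$ in Section~\ref{sec:step}. The connectivity of $X^{k-1}\to X^k$ tends to infinity
because the dimensions are distinct. Define
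\[U_p=\colim_kU^k_p,\qquad X=\colim_kX^k\simeq\colim_JU_p.\]
Then $X$ is an $N$-connected local space with an action of $G$. The action is classified by a map
$B\to\Baut(X)$, which loops to $G\to\aut(X)$. Let $\iota^k_p\colon U^k_p\to X^k$ be the structure map.

\begin{proposition}\label{component}
The map $G_0\to\aut_1(X)$ is an equivalence. Further, a self-map $f$ of $X$ is homotopic to the identity if,
for all $p$ and $k$, the composite
\[U^k_p\longrightarrow X\stackrel{f}{\longrightarrow}X\longrightarrow X^k\]
is homotopic to $\iota^k_p$.
\end{proposition}

\begin{proof}
Fix $p$ and let $M_k$ be the component of $\iota^k_p$ in $\Map(U^k_p,X^k)$. These spaces form a tower under
$(K_p)_0$. If $p(k)=p$ then Proposition~\ref{step}~(b) shows that $\pi_a(K_p)\to\pi_a(M_k)$ is injective for
$a\geq 1$, and that the image of $\pi_a(M_k)\to\pi_a(M_{k-1})$ is the image of $\pi_a(K_p)$. This happens for
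infinitely many $k$. So the tower $\{\pi_a(M_k)\}$ is pro-isomorphic to the constant tower $\pi_a(K_p)$, and
in particular its $\lim^1$ is trivial. The Milnor exact sequence shows that $(K_p)_0\to\lim_kM_k$ is an
equivalence. By Lemma~\ref{limit}, $\lim_kM_k$ is a union of components of $\Map(U_p,X)$. Being connected, it
is the component $\Map(U_p,X)_0$ of the structure map.

It follows that the maps $G_0\to\Map(U_p,X)_0$, which are natural in $p$, are Postnikov sections. For both
$p=2i-1$ and $p=2i$ the target is $\tau_{\leq i-1}G_0$. The limit of these spaces over $J^{\mathrm{op}}$ is
therefore the limit of the Postnikov tower, and
\[G_0\longrightarrow\lim_{p}\Map(U_p,X)_0\]
is an equivalence. The right side is a union of components of $\lim_p\Map(U_p,X)\simeq\Map(X,X)$, and it
consists of exactly the maps $f$ in the statement. It is connected and contains the identity, so it is
$\aut_1(X)$.
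\end{proof}

By Lemma~\ref{homology},
\begin{equation}\label{total}
\widetilde H_*(X;R)\cong\bigoplus_SH_*(T_S;R)\,s_S,
\end{equation}
where $S$ runs over the cliques of all the rounds. Each clique belongs to a single round.

\begin{proof}[Proof of Theorem~\ref{main} (a) and (c)]
Part~(a) follows from Proposition~\ref{component} by taking classifying spaces. Under the hypotheses of~(c),
every space in the construction is equivalent to a countable complex, so the colourings are injective. The
coverings $\widetilde P\to P$ are finite. There are thus finitely many vertices of each dimension, and
finitely many cliques of each total dimension. Each $T_S$ is a connected loop space whose homotopy groups are
finitely generated over $R$, so the same holds for its homology with coefficients in $R$. Now
apply~(\ref{total}).
\end{proof}

\section{An extension to the group of components}

To complete the proof we show that every self-equivalence of $X$ permutes the markers. In this section
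homology is rational unless stated otherwise.

Each $U^k_p$ is connected and has a homotopy fixed point, being an equivariant thickening of a point. Its
orbit maps are therefore null homotopic, and so are the maps $T_S\to X$. It follows from~(\ref{clique}) that
the reduced diagonal on~(\ref{total}) is
\begin{equation}\label{diagonal}
\overline\Delta(u\,s_S)=\sum_{S=S'\sqcup S''}\ \sum\pm\,u's_{S'}\otimes u''s_{S''},
\end{equation}
where $S'$ and $S''$ are nonempty and $\Delta u=\sum u'\otimes u''$. For a vertex $v$ write
$s_v=1\,s_{\{v\}}$.

\begin{lemma}\label{product}
Let $g\colon S^a\times S^b\to X$ be a map with $a\neq b$. Suppose that the images $x\in H_a(X)$ and
$y\in H_b(X)$ of the two spheres are nonzero. Then $x$ and $y$ are linear combinations of classes $s_v$. If
$s_v$ occurs in $x$ and $s_w$ occurs in $y$ then $\{v,w\}$ is a clique.
\end{lemma}

\begin{proof}
By~(\ref{diagonal}) the primitives are the sum of the terms in~(\ref{total}) with $|S|=1$. So
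$x=\sum x_vs_v$ and $y=\sum y_vs_v$ with $x_v,y_v\in H_*(T_{\{v\}})$. The image $z=\sum z_Ss_S$ of the top
class satisfies $\overline\Delta z=x\otimes y\pm y\otimes x$. Compare components indexed by a pair of vertices
$(v,w)$.

If $v=w$ the component of $\overline\Delta z$ is zero. As $a\neq b$, one of $x_v$ and $y_v$ must vanish. Now
suppose that $x_v\neq 0$ and $y_w\neq 0$. Then $y_v=0$, so the $(v,w)$ component is $x_vs_v\otimes y_ws_w$. It
is nonzero and concentrated in bidegree $(a,b)$. Hence $S=\{v,w\}$ is a clique and $z_S\neq 0$.
By~(\ref{diagonal}) this component has the nonzero homogeneous parts $\pm s_v\otimes z_Ss_w$ and
$\pm z_Ss_v\otimes s_w$. Therefore $d(v)=a$ and $d(w)=b$, so $x_v$ and $y_w$ have degree zero.
\end{proof}

\begin{lemma}\label{permute}
Let $f$ be a self-equivalence of $X$. For each round $k$ there is a unique $\gamma_k\in\pi_0(G)$ such that
$f_*(s_{(\alpha,n,i)})$ is a nonzero multiple of $s_{(\gamma_k\alpha,n,i)}$ for every vertex of that round.
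Moreover, $q_{\gamma_k\alpha,n}\circ f\circ j_{\alpha,n}$ is an equivalence for every marker of that round.
\end{lemma}

Here $q_{\alpha,n}$ is extended to $X$ by the retraction onto $X^k$.

\begin{proof}
Fix a marker $(\alpha,n)$ of round $k$. Apply Lemma~\ref{product} to the restriction of $f\circ j_{\alpha,n}$
to two factors $i\neq i'$ of $C_n$. The dimension of a vertex determines $k$, $n$ and $i$. So the two image
classes involve only vertices of the forms $(\beta,n,i)$ and $(\beta',n,i')$ from round $k$. Two such vertices
form a clique only if $\beta=\beta'$. Thus there is a single element $\pi_n(\alpha)\in\widetilde P_n$ with
\[f_*(s_{(\alpha,n,i)})=\lambda_i\,s_{(\pi_n(\alpha),n,i)}\quad\text{for all }i.\]
The coefficient $\lambda_i$ lies in $R$, since it is the degree of
$h=q_{\pi_n(\alpha),n}\circ f\circ j_{\alpha,n}$ on the $i^{th}$ sphere. The same reasoning applied to a
homotopy inverse of $f$ shows that $\pi_n$ is a bijection and that $\lambda_i$ is a unit in $R$. On
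$H^*(C_n;R)$ the map $h^*$ multiplies the $i^{th}$ generator by $\lambda_i$ modulo decomposables. So $h^*$ is
onto, hence is an isomorphism, and $h$ is an equivalence.

Let $(\alpha,n)$ and $(\beta,n')$ be markers of round $k$ with $\alpha\leq\beta$ and $n<n'$. One vertex from
each gives a clique, so~(\ref{clique}) and Lemma~\ref{product} imply that $\pi_n(\alpha)\leq\pi_{n'}(\beta)$.
If $\alpha=\beta$ then both sides have the same colour, so they are equal. The maps $\pi_n$ therefore define a
single colour preserving bijection $\pi$ of $\widetilde P$. It preserves order because each colour occurs for
arbitrarily large $n'$. So does its inverse, which comes from a homotopy inverse of $f$. By Lemma~\ref{poset},
$\pi$ lies over the identity of $P$. It is therefore given by a unique element of
$\pi_0(K_{p(k)})=\pi_0(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (b)]
By Proposition~\ref{component} it remains to show that $\pi_0(G)\to\mathcal{E}(X)$ is bijective. It is
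injective because $\pi_0(G)$ freely permutes the linearly independent classes $s_v$.

Let $f$ be a self-equivalence and take the elements $\gamma_k$ from Lemma~\ref{permute}. Represent them by
points of $G$ and put $f_k=\gamma_k^{-1}\circ f$. Write $p=p(k)$. The compression of $f_k$ to a map
$U^k_p\to X^k$ is marked. By Proposition~\ref{step}~(a),
\begin{equation}\label{trivial}
\text{the compression of $f_k$ to a map }U^{k-1}_p\to X^{k-1}\text{ is homotopic to }\iota^{k-1}_p.
\end{equation}

Suppose that $m<k$, and that either $p(m)=p$ or there is an arrow $p(m)\to p$. For a marker $(\alpha,n)$ of
round $m$, the map $j_{\alpha,n}$ factors through $U^{k-1}_p$ and $q_{\alpha,n}$ factors through $X^{k-1}$.
So~(\ref{trivial}) shows that $q_{\alpha,n}\circ f_k\circ j_{\alpha,n}$ is homotopic to the identity. On the
other hand, $f_k$ sends $s_{(\alpha,n,i)}$ to a multiple of $s_{(\gamma_k^{-1}\gamma_m\alpha,n,i)}$, and
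$q_{\alpha,n}$ annihilates this class unless $\gamma_m=\gamma_k$. Hence $\gamma_m=\gamma_k$.

Since $J$ is connected and each object is used infinitely often, all the $\gamma_k$ are equal to one element
$\gamma$. For each $p$, statement~(\ref{trivial}) now holds for $\gamma^{-1}\circ f$ and arbitrarily large $k$,
and hence for all $k$ by compressing further. Proposition~\ref{component} shows that $\gamma^{-1}\circ f$ is
homotopic to the identity. Thus $G\to\aut(X)$ is an equivalence, and so is $B\to\Baut(X)$.
\end{proof}

\end{document}
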